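\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\lam{\lambda}
\def\pa{\partial}
\def\bu{\beta_{\mathrm{u}}}
\def\ba{\beta_{\mathrm{a}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\rlct}{rlct}

\title{The uniform oscillation exponent of a real analytic critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a formula for the rate at which oscillatory integrals with a real analytic phase $f$ decay uniformly under small smooth perturbations of $f$. This rate is the infimum of the individual decay exponents of the analytic germs in one more variable that have $f$ as a hyperplane section. This answers a question of Arnold. As a consequence, Arnold's conjecture on uniform estimates with the worst exponent of the adjacent singularities holds for every phase that is independent of one of its variables. If $f$ has finite multiplicity, the conjecture holds for $f+t^M$ up to an error $O(1/M)$.
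\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f:(\bR^n,0)\to(\bR,0)$ be a real analytic germ with a critical point at the origin. The critical point need not be isolated. For a real phase $g$ and a compactly supported amplitude $\varphi$, write
$$
I(\lam;g,\varphi)=\int e^{i\lam g(x)}\varphi(x)\,dx .
$$
Three exponents measure the decay of these integrals as $\lam\to\infty$.

The {\it individual exponent} $\beta(g,p)$ of an analytic function $g$ at a point $p$ is the supremum of the $\beta\ge0$ for which $p$ has a neighborhood $U$ with $I(\lam;g,\varphi)=O(\lam^{-\beta})$ for all $\varphi\in C_c^\infty(U)$. We put $\beta(f)=\beta(f,0)$. This is the classical invariant. Up to sign it is the largest pole of the distribution $(f+i0)^s$, and it can be studied with resolutions of singularities and Newton polyhedra, see \cite{Va} and \cite[Vol.~II, Part II]{AGV}.

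The {\it uniform exponent} $\bu(f)$ is the supremum of the $\beta\ge0$ for which there are a neighborhood $U$ of $0$ and constants $N,\eta,C>0$ such that
\begin{equation}\label{eqUnif}
|I(\lam;f+g,\varphi)|\le C\|\varphi\|_{C^N}\,\lam^{-\beta}
\end{equation}
for all $\lam\ge2$, all $\varphi\in C_c^\infty(U)$, and all real $g\in C^\infty(U)$ with $\|g\|_{C^N}<\eta$.

A {\it deformation} of $f$ is an analytic germ $F(x,y)=F_y(x)$, with finitely many parameters $y$, such that $F_0=f$. The {\it adjacent exponent} is the worst individual exponent of the singularities near $f$:
$$
\ba(f)=\inf_F\ \lim_{\epsilon\to0}\ \inf_{|p|,|y|<\epsilon}\beta(F_y,p),
$$
where $F$ runs over all deformations. One has $\bu(f)\le\ba(f)\le\beta(f)$.

Arnold asked how the uniform exponent can be calculated from the phase at the degenerate point \cite[Problem 1972-5]{ArP}. He first conjectured that $\bu=\beta$, see \cite{Ar72,Ar73}. A weaker conjecture of his, on uniform estimates with the maximal singularity index, says that $\bu=\ba$, see \cite{Ka11}. The classical results are these:

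\begin{theorem}\label{thmKnown}$\;$
\begin{enumerate}
\item (Duistermaat \cite{Du}, Colin de Verdi\`ere \cite{CdV}) If $f$ is simple or parabolic, then $\bu(f)=\beta(f)$.
\item (Karpushkin \cite{Ka86}, see also \cite{PSS}) If $n=2$, then $\bu(f)=\beta(f)$.
\item (Varchenko \cite{Va}) For $n=3$ there are germs with $\ba(f)<\beta(f)$.
\item (Karpushkin \cite{Ka11}) There is a germ with $\bu(f)=\ba(f)<\beta(f)$.
\end{enumerate}
\end{theorem}

Some of these results were stated for analytic perturbations only. By Theorem \ref{thmMain} below, this does not affect the exponent. For the integrability of $|f|^{-s}$ in the complex domain, the uniform and individual exponents always agree, by Demailly--Koll\'ar \cite{DK}, see also \cite{PS}. In the real domain, part (3) rules this out. To our knowledge, no formula for $\bu(f)$ valid for all $f$ has been given.

\subsection{Main results}
An {\it extension} of $f$ is an analytic germ $G(x,z)$ at the origin of $\bR^n\times\bR^k$ with $G(x,0)=f(x)$. As a function this is the same as a deformation. The difference is that we now regard $G$ as a single phase and integrate over all $n+k$ variables.

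\begin{theorem}\label{thmMain}
Let $f:(\bR^n,0)\to(\bR,0)$ be a real analytic germ with a critical point at $0$. The following numbers coincide:
\begin{enumerate}[label=(\alph*)]
\item the uniform exponent $\bu(f)$,
\item the infimum of $\beta(G)$ over the extensions $G(x,t)$ of $f$ to $n+1$ variables,
\item the infimum of $\beta(G)$ over the extensions of $f$ to any number of variables,
\item the adjacent exponent $\ba(f^+)$ of the germ $f^+(x,t)=f(x)$ in $n+1$ variables,
\item the limit of $\ba(f(x)+t^M)$ as $M\to\infty$.
\end{enumerate}
\end{theorem}

The equality of (a) and (b) is our answer to Arnold's question. The number (b) involves no uniformity in parameters and no non-analytic perturbations. Each $\beta(G)$ is read off from the asymptotic expansion for one fixed analytic phase.

Denote by $\rlct(G)$ the real log canonical threshold of $G$, the supremum of the $s$ for which $|G|^{-s}$ is integrable near $0$.

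\begin{corollary}\label{corMain}
With $f$ as above, and $G$ running over the extensions of $f$ to $n+1$ variables:
\begin{enumerate}
\item $\bu(f)=\beta(f)$ if and only if $\beta(G)\ge\beta(f)$ for all $G$.
\item $\bu(f^+)=\ba(f^+)$. That is, the weaker conjecture of Arnold holds for every phase that is independent of one of its variables.
\item $\min\{\bu(f),1\}=\inf_G\min\{\rlct(G),1\}$.
\end{enumerate}
\end{corollary}

We can say more when $f$ has {\it finite multiplicity}, that is, when $\bR\{x\}/(\pa_1f,\ldots,\pa_nf)$ has finite dimension.

\begin{theorem}\label{thmFinite}
Suppose that $f$ has finite multiplicity. Then:
\begin{enumerate}
\item $\bu(f)$ is rational. In every deformation of $f$, the estimate (\ref{eqUnif}) holds with $N=2n$ and with $\lam^{-\bu(f)}(\log\lam)^q$ in place of $\lam^{-\beta}$, for some $q$.
\item In Theorem \ref{thmMain} (b) it is enough to consider extensions of finite multiplicity.
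\item There is a constant $C$ such that for all $M\ge2$,
$$
\bu(f)\le\bu(f+t^M)\le\ba(f+t^M)\le\bu(f)+C/M .
$$
\end{enumerate}
\end{theorem}

We do not assert that $\bu=\ba$ for arbitrary germs, and we do not determine the optimal $q$.

By Fubini's theorem, (a) is at most (b). For the converse one must place the worst perturbations of $f$ on a single analytic arc, and then show that integration along the arc causes almost no extra decay. The proof has three steps.

First, we replace the oscillatory integral by a non-oscillatory one, which is a constructible function of all parameters. This follows the stationary set method of Basu, Guo, Zhang, and Zorin-Kranich \cite{BGZZ}. We use a kernel with vanishing moments instead of a sublevel set, so that exponents larger than one remain visible. Constructible functions were applied to oscillatory integrals earlier by Cluckers and Miller \cite{CM16}, and their suprema in families are studied in \cite{BSV}.

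Second, we resolve the singularities of this constructible function and restrict it to monomial arcs $(t^K,c_2t,c_3t,\ldots)$ with $K$ large. These arcs lie in one o-minimal family, so the number of sign changes along them is bounded independently of $K$. As in the theory of Chebyshev systems, a polynomial amplitude of bounded degree then removes all cancellation. The cost in the exponent is $O(1/K)$.

Third, a localization at scale $\lam^{-1/d}$ reduces smooth perturbations and non-isolated critical points to polynomial perturbations of degree $d$ that are Morse away from a small ball.

\subsection{Application: Fourier transforms}
For a fixed deformation $F$, define $\bu(F)$ by requiring (\ref{eqUnif}) only for $g=F_y-f$ with $y$ small. We say that $F$ {\it contains the linear perturbations} if $y=(y',\xi)$ and $F(x,y)=F'(x,y')+\xi\cdot x$. The smallest such family is $f(x)+\xi\cdot x$. Its uniform exponent is the decay rate of the Fourier transforms of smooth measures on the graph of $f$, near the origin and near the normal direction there. For $n=2$ this rate is known, see \cite{IM}.

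\begin{theorem}\label{thmFamily}
Suppose that $0$ is an isolated critical point of $f$ in $\bR^n$. Let $F$ be a deformation containing the linear perturbations, with $\bu(F)<n/2$. Then $\bu(F)$ is rational, and
$$
\bu(F)=\inf\ \beta\big(F(x,y(t))-u(t)\big),
$$
where the infimum is over the analytic arcs $(y(t),u(t))$ through the origin, and $\beta$ is taken in the $n+1$ variables $(x,t)$.
\end{theorem}

The variable $t$ cannot be dropped here. In Example \ref{exaRays} all members of the family have arbitrarily large individual exponents, while $\bu(F)<3/2$.

\subsection{Layout}
Section \ref{secPrel} collects elementary estimates and facts about constructible functions. In Section \ref{secArcs} we construct the arcs, and in Section \ref{secExt} we turn them into extensions of $f$. The results above are proved in Section \ref{secProofs}. Section \ref{secExa} contains examples.

\section{Preliminaries}\label{secPrel}

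The letters $c$ and $C$ denote positive constants that may change from line to line. We write $B_r$ for the open ball of radius $r$ about $0$ in $\bR^n$.

\subsection{Oscillatory integrals}

\begin{lemma}\label{lemFubini}
If $G$ is an extension of $f$, then $\bu(f)\le\bu(G)\le\ba(G)\le\beta(G)$.
\end{lemma}
\begin{proof}
The set $U$ in (\ref{eqUnif}) may be shrunk, since perturbations can be multiplied by a fixed cutoff function. If $g(x,z)$ is small in $C^N$ and $z$ is small, then $(G+g)(\cdot,z)-f$ is small in $C^N$. Applying (\ref{eqUnif}) for each $z$ and integrating over $z$ gives the first inequality. The other two follow from the definitions.
\end{proof}

We need the following standard form of the stationary phase estimate.

\begin{lemma}\label{lemSP}
There is an integer $q_0=q_0(n)$ with the following property. Let $g$ vary in a bounded set of real $C^\infty$ functions on a neighborhood of a closed ball, and let $\varphi\in C^{n+1}(\bR^n)$ be supported in this ball. If $0<\sigma\le1$ and $|\nabla g|+|\det\Hess g|\ge\sigma$ on the support of $\varphi$, then
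$$
|I(\lam;g,\varphi)|\le C\sigma^{-q_0}\|\varphi\|_{C^{n+1}}|\lam|^{-n/2}.
$$
\end{lemma}
\begin{proof}
We may assume that $|\lam|\ge1$. At the cost of a power of $\sigma$, a partition of unity reduces us to $\varphi$ supported in a ball of radius $c\sigma$. For $c$ small, one of two things happens on this ball.

If $|\nabla g|\ge\sigma/4$ throughout, we integrate by parts $n$ times. Otherwise the least singular value of $\Hess g$ at some point of the ball is at least a constant times $\sigma$, and hence $|\nabla g(x+v)-\nabla g(x)|\ge c\sigma|v|$ for $x$ and $x+v$ in the ball. In this case write
$$
|I(\lam;g,\varphi)|^2=\iint e^{i\lam(g(x+v)-g(x))}\varphi(x+v)\overline{\varphi(x)}\,dx\,dv .
$$
The functions $(g(x+v)-g(x))/|v|$ of $x$ are bounded in $C^\infty$. Integrating by parts $n+1$ times bounds the inner integral by a power of $\sigma^{-1}$ times $C\|\varphi\|^2_{C^{n+1}}(1+|\lam v|)^{-n-1}$. Now integrate over $v$.
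\end{proof}

\subsection{A kernel with vanishing moments}
Let $\kappa(v)$ be the $n$-th derivative of $\max\{1-v^2,0\}^{n+4}$. It is a semialgebraic $C^3$ function supported in $[-1,1]$. Its Fourier transform $\hat\kappa(\xi)=\int\kappa(v)e^{-i\xi v}dv$ vanishes to order $n$ at $0$, and $\hat\kappa(1)\neq0$. For a finite signed measure $\nu$ on $\bR$ with compact support, and $h>0$, put
$$
I_\nu(\lam)=\int e^{i\lam v}d\nu(v),\qquad D_\nu(h,u)=\int\kappa\Big(\frac{v-u}{h}\Big)d\nu(v).
$$

\begin{lemma}\label{lemKernel}
With a constant $C$ that depends only on $n$:
\begin{enumerate}
\item If $0\le\beta\le n$ and $|I_\nu(\lam)|\le B|\lam|^{-\beta}$ for all $\lam\ne0$, then
$$|D_\nu|+h|\pa_hD_\nu|+h|\pa_uD_\nu|\le CBh^\beta.$$
\item $|I_\nu(1/h)|\le C\int|\pa_uD_\nu(h,u)|\,du$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Fourier inversion, $D_\nu(h,u)=\frac1{2\pi}\int\hat\kappa(\xi)e^{-i\xi u/h}I_\nu(\xi/h)\,d\xi$. The same formula gives $-h\pa_hD_\nu$ and $-h\pa_uD_\nu$ if $\kappa$ is replaced by $v\kappa'$ and $\kappa'$, respectively. The Fourier transforms of all three kernels are $O(\min\{|\xi|^n,|\xi|^{-2}\})$. This proves (1).

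For (2), note that $\int D_\nu(h,u)e^{iu/h}du=h\,\hat\kappa(1)I_\nu(1/h)$, and integrate by parts on the left.
\end{proof}

\subsection{Constructible functions}
In this paper subanalytic means globally subanalytic. A function on a subanalytic set is {\it constructible} if it is a sum of products of subanalytic functions and logarithms of positive subanalytic functions. {\it Definable} means definable in the structure $\bR_{\mathrm{an},\exp}$. Constructible functions are definable, and so is the function $(t,K)\mapsto|t|^K$.

\begin{theorem}\label{thmTame}$\;$
\begin{enumerate}
\item (Comte--Lion--Rolin \cite{CLR}, Cluckers--Miller \cite[Theorem 1.3]{CM11}) If $\Theta(x,w)$ is subanalytic and integrable in $x$ for every $w$, then $\int\Theta(x,w)\,dx$ is constructible.
\item (van den Dries--Macintyre--Marker \cite{DMM}) The structure $\bR_{\mathrm{an},\exp}$ is o-minimal. Hence, for a definable family of continuous real functions on an interval, there is an $m$ such that, for each member, at most $m$ points cut the interval into pieces on which this member is monotone and does not change sign; see \cite[Chapter 3]{vdD}.
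\item (Hironaka, see \cite[Theorem 0.1]{BM}) A compact subanalytic set is the image, under an analytic map, of a compact real analytic manifold of the same dimension.
\item (Hironaka, see \cite[\S4]{BM}) Let $X$ be a compact real analytic manifold, with finitely many analytic functions on it. There is an analytic surjection onto $X$ from a compact real analytic manifold, which is a local isomorphism on a dense open set, such that in suitable local coordinates each of the pulled back functions is zero or a monomial times a unit.
\end{enumerate}
\end{theorem}

\section{Constructible functions along monomial arcs}\label{secArcs}

The next lemma bounds a constructible function by a power of one coordinate $h$, and finds arcs on which the bound is nearly attained. Two points will matter later. The arcs all come from one map $\phi$, and $q$ does not depend on $K$.

\begin{lemma}\label{lemArc}
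Let $\Omega\subset\bR^e$ be a bounded open subanalytic set, and let $h,\rho,\sigma$ be three of the coordinates, with values in $(0,1)$ on $\Omega$. Let $D$ be a bounded, continuous, constructible function on $\overline\Omega\cap\{h>0\}$. Then there are a rational number $b\in[0,n/2]$ and an integer $q\ge1$ such that:
\begin{enumerate}
\item $|D|\le C\sigma^{-q}h^b|\log h|^q$ at all points of $\Omega$ where $h$ and $\rho$ are small enough.
\item If $b<n/2$, there is an analytic map $\phi:[-t_0,t_0]^2\to\overline\Omega$, with $0<t_0<1$ and $\rho(\phi(0))=0$, that has the following property. For every large integer $K$, along the arc $t\mapsto\phi(t^K,t)$,
$$
K\le\ord_th\le qK,\qquad \ord_t\sigma\le q,\qquad |D|\ge c_K\,t^qh^b\quad\text{for small }t>0,
$$
with $c_K>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: a normal form.} A subanalytic function $g$ is the quotient of the bounded subanalytic functions $g/(1+g^2)$ and $1/(1+g^2)$. So on $\Omega$, the function $D$ is a polynomial in finitely many bounded subanalytic functions $g_1,\ldots,g_J$, and in the inverses and logarithms of those among them that are positive. Let $\Gamma\subset\Omega\times\bR^J$ be the graph of $(g_1,\ldots,g_J)$. Theorem \ref{thmTame} (3) gives a compact analytic manifold $X$ of dimension $e$ mapping onto $\overline\Gamma$. Let $\pi:X\to\overline\Omega$ be the induced map.

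Discard the components of $X$ on which $\pi$ has rank less than $e$ everywhere. Their images have measure zero and $\Omega$ is open, so $\pi$ remains surjective. Now $\pi$ is a local isomorphism on a dense open set. Since $\dim(\overline\Gamma\setminus\Gamma)<e$, a dense open subset of $X$ maps into $\Gamma$. On this subset each $g_j\circ\pi$ agrees with an analytic function on $X$.

By Theorem \ref{thmTame} (4), we may assume that each point of $X$ is the center of a small coordinate cube in which these functions are zero or monomials times units, and in which
$$
h=\text{unit}\cdot\prod z_i^{m_i},\qquad \sigma=\text{unit}\cdot\prod z_i^{s_i}.
$$
Off the coordinate hyperplanes we obtain, by density and continuity, a finite sum
\begin{equation}\label{eqNF}
D\circ\pi=\sum_{\ell}a_\ell(z)\prod_{i=1}^e(\log|z_i|)^{\ell_i},
\end{equation}
where each $a_\ell$ is a convergent power series divided by a monomial. We ignore the cubes in which all $a_\ell$ vanish.

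Let $o_i=\min_\ell\ord_{z_i}a_\ell$, and let $j_i$ be the largest $\ell_i$ among the $\ell$ attaining this minimum. The logarithms of the coordinates are algebraically independent over the convergent power series, as one sees from their monodromy. Hence, for generic fixed values of the other coordinates, $D\circ\pi$ is asymptotic to a non-zero multiple of $z_i^{o_i}(\log|z_i|)^{j_i}$ as $z_i\to0$. Since $D$ is bounded, $o_i\ge0$, and $j_i=0$ if $o_i=0$. Thus every $a_\ell$ is analytic, and is divisible by $z_i$ whenever $\ell_i>0$.

{\it Step 2: the upper bound.} Cover the compact set $\{h=\rho=0\}\subset X$ by finitely many such cubes, centered on this set and slightly shrunk. They also cover the locus where $h$ and $\rho$ are small. In each cube let $S=\{i\mid m_i>0,\ s_i=0\}$. Let $b$ be the minimum of $n/2$ and of the numbers $o_i/m_i$, for $i\in S$ and for all the cubes.

By Step 1, the logarithms with $i\notin S$ are absorbed by the coefficients. So each term of (\ref{eqNF}) is at most $C\prod_{i\in S}|z_i|^{bm_i}\,|\log|z_i||^{\ell_i}$. For $i\in S$ we have $|\log|z_i||\le C|\log h|$. If $i\notin S$ and $m_i>0$, then $s_i>0$. Therefore, for $q$ large,
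$$
\prod_{i\in S}|z_i|^{bm_i}\le Ch^b\prod_{i\notin S}|z_i|^{-bm_i}\le Ch^b\sigma^{-q}.
$$
This proves (1) on a dense set, and hence everywhere.

{\it Step 3: the arcs.} Suppose that $b<n/2$. After renumbering, $b=o_1/m_1$ with $1\in S$ in one of the cubes. Write $z=(z_1,z')$ and $a_\ell=z_1^{o_1}a_\ell^0(z')+O(z_1^{o_1+1})$. Let $d_0$ be the least order at $z'=0$ of the $a_\ell^0$, and let $P_\ell$ be the homogeneous part of degree $d_0$ of $a_\ell^0$. By the algebraic independence of logarithms, we can choose $c_2,\ldots,c_e>0$ such that the polynomial
$$
R(T_1,T)=\sum_\ell P_\ell(c_2,\ldots,c_e)\,T_1^{\ell_1}\prod_{i\ge2}(T+\log c_i)^{\ell_i}
$$
satisfies $R(T_1,0)\not\equiv0$. Then $R(KT,T)\not\equiv0$ for all but finitely many $K$.

Put $\phi(z_1,t)=\pi(z_1,c_2t,\ldots,c_et)$. For $K>d_0$ and $t\to0^+$,
$$
D(\phi(t^K,t))=t^{Ko_1+d_0}\big(R(K\log t,\log t)+o(1)\big).
$$
So for large $K$ we have $|D|\ge c_Kt^{Ko_1+d_0}$ along the arc. Moreover $\ord_th=Km_1+\sum_{i\ge2}m_i$, which gives $h^b=O(t^{Ko_1})$, and $\ord_t\sigma=\sum_{i\ge2}s_i$. This proves (2), after enlarging $q$.
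\end{proof}

\section{Extensions with small exponent}\label{secExt}

Let $F$ be a deformation of $f$ containing the linear perturbations. Fix $0<r<1$ such that $F$ is analytic near $\{|x|\le2r,\ |y|\le r\}$.

\begin{definition}
Let $0<\rho<r$. A parameter $y$ is {\it $\rho$-regular} if $|y|<\rho$ and $F_y$ has no degenerate critical point in the shell $\rho\le|x|\le2r$.
\end{definition}

\begin{proposition}\label{propCore}
There are a rational number $b=b(F)\in[0,n/2]$ and constants $q,\rho_0,A>0$ such that:
\begin{enumerate}
\item If $\rho<\rho_0$ and $y_*$ is $\rho$-regular, then there is a constant $C$ with
\begin{equation}\label{eqReg}
|I(\lam;F_y,\varphi)|\le C\|\varphi\|_{C^{2n}}\,\lam^{-b}(\log\lam)^q
\end{equation}
for all $y$ near $y_*$, all $\lam\ge2$, and all $\varphi\in C_c^\infty(B_r)$.
\item If $b<n/2$, then for every large integer $K$ there is an analytic arc $(y(t),u(t))$ through the origin such that the extension $G_K(x,t)=F(x,y(t))-u(t)$ satisfies
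$$
\beta(G_K+at^M)\le b+A/K\qquad\text{for all }a\in\bR\text{ and all integers }M\ge AK.
$$
\end{enumerate}
\end{proposition}

\subsection{The constructible function}
Fix a semialgebraic $C^{2n}$ function $\chi$ that equals $1$ on $B_r$ and is supported in $B_{2r}$. For $h>0$, $u\in\bR$, and $|y|\le r$, put
$$
D(h,u,y)=\int\kappa\Big(\frac{F(x,y)-u}{h}\Big)\chi(x)\,dx .
$$
This is $D_\nu(h,u)$ for the push-forward $\nu$ of $\chi\,dx$ by $F_y$. It is bounded and continuous, and it is constructible by Theorem \ref{thmTame} (1). If $h\le1$, it vanishes for $|u|\ge u_0:=1+\max|F|$.

Let $Q$ be the set of triples $(y,\rho,\sigma)$ with $0<\sigma<\rho<r$, $|y|<\rho$, and
\begin{equation}\label{eqQ}
\min_{\rho\le|x|\le2r}\big(|\nabla F_y(x)|+|\det\Hess F_y(x)|\big)>\sigma .
\end{equation}
The left-hand side is continuous and subanalytic in $(y,\rho)$. So $Q$ is open and subanalytic, and (\ref{eqQ}) holds on $\overline Q$ with $\ge$ in place of $>$.

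Apply Lemma \ref{lemArc} to $D$ on $\Omega=(0,1)\times(-u_0,u_0)\times Q$. This defines $b$ and $q$. By Theorem \ref{thmTame} (2), $\int|\pa_uD|\,du\le C\sup_u|D|$, uniformly in $h$ and $y$. Lemma \ref{lemKernel} (2) and Lemma \ref{lemArc} (1) now give a $\rho_0\in(0,r)$ such that
\begin{equation}\label{eqChi}
|I(\lam;F_y,\chi)|\le C\sigma^{-q}|\lam|^{-b}(\log|\lam|)^q
\end{equation}
for $|\lam|\ge2$ and $(y,\rho,\sigma)\in Q$ with $\rho<\rho_0$. Here negative $\lam$ are handled by conjugation, and bounded $\lam$ by the trivial estimate. By continuity, (\ref{eqChi}) also holds at the points of $\overline Q$ with $\sigma>0$ and $\rho<\rho_0$.

\subsection{Proof of Proposition \ref{propCore} (1)}
For some $\sigma>0$ we have $(y_*,\rho,\sigma)\in Q$. So (\ref{eqChi}) holds with this $\sigma$ for all $y$ in a neighborhood of $y_*$. Since $\varphi=\chi\varphi$ and $F$ contains the linear perturbations,
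$$
I(\lam;F_y,\varphi)=(2\pi)^{-n}\int\hat\varphi(\zeta)\,I(\lam;F_{y+(0,\zeta/\lam)},\chi)\,d\zeta ,
$$
where $|\hat\varphi(\zeta)|\le C\|\varphi\|_{C^{2n}}(1+|\zeta|)^{-2n}$. For $|\zeta|\le c\lam$ we use (\ref{eqChi}). The remaining $\zeta$ contribute at most $C\|\varphi\|_{C^{2n}}\lam^{-n}$. \qed

\subsection{Proof of Proposition \ref{propCore} (2)}
Let $\phi$ be as in Lemma \ref{lemArc} (2), and write
$$\phi(t^K,t)=(h(t),u(t),y(t),\rho(t),\sigma(t)).$$
Then $y(0)=0$, because $|y(t)|\le\rho(t)$. Additive constants do not affect individual exponents, so the value $u(0)$ is irrelevant and may be subtracted at the end. Set $l=q^2+q+2$. Fix $a\in\bR$ and $M\ge qK+l$, and put
$$
G=F(x,y(t))-u(t)+at^M,\qquad \Delta(h,t)=\int\kappa\big(G(x,t)/h\big)\chi(x)\,dx=D\big(h,u(t)-at^M,y(t)\big).
$$
We may assume that $\beta(G)>0$. Fix $\beta'$ with $0\le\beta'<\beta(G)$ and $\beta'\le n/2$. We will show that $\beta'\le b+A/K$, with $A$ independent of $K$, $a$, $M$, and $\beta'$. The constants $c$ and $C$ may depend on all of these.

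{\it Step 1: the moments of $\Delta$ are small.} Choose smooth non-negative functions $\varphi(x)$ and $\psi(t)$, equal to $1$ near $0$. If their supports are small enough, then
$$I(\lam;G,\varphi(x)t^j\psi(t))=O(|\lam|^{-\beta'})\qquad\text{for every }j\ge0.$$
Shrink the support of $\psi$ further, so that on it $\sigma(t)\ge c|t|^q$ and $\varphi=1$ on $B_{\rho(t)}$. Then $\chi-\varphi$ is supported in the shell $\rho(t)\le|x|\le2r$. By (\ref{eqQ}) and Lemma \ref{lemSP},
$$
|I(\lam;F_{y(t)},\chi-\varphi)|\le C|t|^{-qq_0}|\lam|^{-n/2}\qquad(t\neq0).
$$
Put $w=2qq_0$. Adding the two estimates, we get $I(\lam;G,\chi(x)t^{w+j}\psi(t))=O(|\lam|^{-\beta'})$ for all $j\ge0$. Now apply Lemma \ref{lemKernel} (1) to the push-forward of $\chi\,t^{w+j}\psi\,dx\,dt$ by $G$. The result is
\begin{equation}\label{eqMom}
\int\Delta(h,t)\,t^{w+j}\psi(t)\,dt=O(h^{\beta'})\qquad(j\ge0).
\end{equation}

{\it Step 2: there is little cancellation.} On each half of $[-t_0,t_0]$ we have $t^K=\pm|t|^K$ and $t^M=\pm|t|^M$. Let $K,M\ge1$ take real values. Then the functions $\Delta(h,\cdot)$, for all $h,K,a,M$, belong to a single definable family. By Theorem \ref{thmTame} (2), each of them changes sign at most $m$ times, with $m$ independent of $h,K,a,M$.

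So for every $h$ there is a polynomial $p_h(t)=\pm\prod(t-t_i)$ of degree at most $m$, with roots in $[-t_0,t_0]$, such that $p_h(t)\Delta(h,t)\ge0$ on $[-t_0,t_0]$. Its coefficients are bounded by $2^m$. Since $w$ is even, (\ref{eqMom}) for $j=0,\ldots,m$ gives
\begin{equation}\label{eqAbs}
\int|\Delta(h,t)|\,|p_h(t)|\,|t|^{w}\psi(t)\,dt\le Ch^{\beta'}.
\end{equation}

{\it Step 3: $\Delta$ is large on an interval.} Let $\tau>0$ be small, and set $h=h(\tau)$ and $W=[\tau,\tau+\tau^{l+1}]$. Then $c\tau^{qK}\le h\le C\tau^K$. For $t\in W$ we have
$$
|h(t)-h|\le C\tau^lh,\qquad |at^M|\le C\tau^lh .
$$
Let $b'=\max\{0,b-1/(qK)\}$, so that $h^{b'}\le C\tau^{-1}h^b$. By (\ref{eqChi}), $|I(\lam;F_{y(t)},\chi)|\le C\tau^{-q^2}|\lam|^{-b'}$ for all $\lam\ne0$ and $t\in W$. The derivative bounds in Lemma \ref{lemKernel} (1) then yield
$$
\big|\Delta(h,t)-D(h(t),u(t),y(t))\big|\le C\tau^{l-q^2}h^{b'}\le C\tau^{q+1}h^b .
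$$
On the other hand, $|D(h(t),u(t),y(t))|\ge c\tau^qh^b$ by Lemma \ref{lemArc} (2). Hence $|\Delta(h,t)|\ge c\tau^qh^b$ for $t\in W$, if $\tau$ is small.

{\it Step 4: comparison.} Since $\pm p_h$ is monic of degree at most $m$ and $|W|\le1$, we have $\int_W|p_h|\ge c|W|^{m+1}$. Restricting the integral (\ref{eqAbs}) to $W$, we find
$$
\tau^{A}h^b\le Ch^{\beta'},\qquad\text{where }A=q+w+(l+1)(m+1).
$$
We have $\tau\ge ch^{1/K}$, and $h\to0$ as $\tau\to0$. Therefore $\beta'\le b+A/K$.

This shows that $\min\{\beta(G),n/2\}\le b+A/K$. For large $K$ the right-hand side is less than $n/2$, so $\beta(G)\le b+A/K$. Finally, $M\ge AK$ implies $M\ge qK+l$. \qed

\section{The uniform exponent}\label{secProofs}

\subsection{Smooth perturbations}
For $d\ge1$ let $V_d$ be the space of real polynomials in $x$ of degree at most $d$, with a Euclidean norm. The deformation $f+P$, with parameter $P\in V_d$, contains the linear perturbations. Let $b_d$ be the number attached to it by Proposition \ref{propCore}.

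\begin{proposition}\label{propSmooth}
We have $\bu(f)\ge b_d-3n/d$.
\end{proposition}
\begin{proof}
Fix $\rho<\rho_0$, and consider the compact set $\mathcal C$ of pairs $(p,T)\in\bR^n\times V_d$ with $|p|\le\rho/2$ and $|T|\le\rho/2$.

For $v\ne0$, the map $H\mapsto\nabla H(v)$ from the homogeneous polynomials of degree $d$ to $\bR^n$ is surjective. By Sard's theorem, for each $(p,T)\in\mathcal C$ there is therefore an arbitrarily small homogeneous $H$ of degree $d$ such that $f+T+H(x-p)$ has no degenerate critical point in $\overline{B_{2r}}\setminus\{p\}$. The parameter $T+H(x-p)$ is then $\rho$-regular. By Proposition \ref{propCore} (1) and compactness, there are a finite set $\mathcal H$ of such polynomials and a constant $C$ with the following property: for each $(p,T)\in\mathcal C$ there is an $H\in\mathcal H$ such that (\ref{eqReg}) holds for the phase $f+T+H(x-p)$.

Let $U=B_{\rho/2}$ and $\varphi\in C_c^\infty(U)$, and let $g\in C^\infty(U)$ satisfy $\|g\|_{C^{d+2n}}<\eta$. Put $\delta=\lam^{-1/d}$. Using a partition of unity at scale $\delta$, write $\varphi$ as a sum of $O(\delta^{-n})$ functions $\varphi_p$. Here $\varphi_p$ is supported within distance $C\delta$ of a point $p\in U$, and $\|\varphi_p\|_{C^j}\le C\delta^{-j}\|\varphi\|_{C^{2n}}$ for $j\le2n$.

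Let $T$ be the Taylor polynomial of $g$ at $p$ of degree $d-1$. If $\eta$ is small, then $(p,T)\in\mathcal C$. Choose $H\in\mathcal H$ as above. The function $E=g-T-H(x-p)$ vanishes to order $d$ at $p$ and is bounded in $C^{d+2n}$. So $\lam|\pa^\alpha E|\le C\delta^{-|\alpha|}$ on the support of $\varphi_p$, for $|\alpha|\le2n$. Hence
$$
|I(\lam;f+g,\varphi_p)|=\big|I\big(\lam;f+T+H(x-p),\,e^{i\lam E}\varphi_p\big)\big|\le C\delta^{-2n}\|\varphi\|_{C^{2n}}\,\lam^{-b_d}(\log\lam)^q .
$$
Summing over $p$ gives (\ref{eqUnif}) for every $\beta<b_d-3n/d$.
\end{proof}

\subsection{Proof of Theorem \ref{thmMain}}
The germs $f^+$ and $f+t^M$ are extensions of $f$. So by Lemma \ref{lemFubini}, the numbers (b), (c), (d), and $\ba(f+t^M)$ are all at least $\bu(f)$. Clearly (c) is at most (b). It remains to bound (b), (d), and $\limsup_M\ba(f+t^M)$ from above by $\bu(f)$.

For small $\delta\ne0$, the function $f+\delta|x|^2$ has a non-degenerate critical point at $0$, with critical value $0$. By the Morse lemma with parameters, the extension $f+t|x|^2$ has exponent $n/2$ at the points $(0,\delta)$, and hence exponent at most $n/2$ at the origin. Similarly, the deformations $f+\delta|x|^2$ of $f^+$ and $f+\delta|x|^2+t^M$ of $f+t^M$ show that
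\begin{equation}\label{eqMorse}
\ba(f^+)\le n/2,\qquad\ba(f+t^M)\le n/2+1/M\quad(M\ge2).
\end{equation}
Thus $\bu(f)\le n/2$, and the theorem holds if $\bu(f)=n/2$.

Suppose that $\bu(f)<n/2$, and let $\epsilon>0$ satisfy $\bu(f)+\epsilon<n/2$. By Proposition \ref{propSmooth}, $b_d<\bu(f)+\epsilon$ for large $d$. Proposition \ref{propCore} (2) then gives an extension $G(x,t)$ and an integer $M_0$ such that
$$
\beta(G+at^M)\le\bu(f)+\epsilon\qquad\text{for all }a\in\bR,\ M\ge M_0 .
$$
Taking $a=0$ bounds (b). The family $G(x,\delta t)$ is a deformation of $f^+$, and its members with $\delta\ne0$ are equivalent to $G$. This bounds (d). The family $G(x,\delta t)+t^M$ is a deformation of $f+t^M$, and its members with $\delta\ne0$ are equivalent to $G+\delta^{-M}t^M$. So $\ba(f+t^M)\le\bu(f)+\epsilon$ for $M\ge M_0$. Now let $\epsilon\to0$. \qed

\begin{proof}[Proof of Corollary \ref{corMain}]
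Part (1) follows from the equality of (a) and (b), since $\bu(f)\le\beta(f)$. For (2), we have $\bu(f)\le\bu(f^+)\le\ba(f^+)=\bu(f)$. For (3), recall that $\beta(G)\ge\rlct(G)$, with equality if $\rlct(G)<1$, see \cite{Va} and \cite[Vol.~II, \S7]{AGV}.
\end{proof}

\subsection{Isolated critical points}
If $0$ is an isolated critical point of $f$, we choose $r$ so that $f$ has no other critical point in $\overline{B_{2r}}$. Then the parameter $y_*=0$ is $\rho$-regular for every $\rho$. So (\ref{eqReg}) holds for all small $y$.

\begin{proof}[Proof of Theorem \ref{thmFamily}]
By (\ref{eqReg}), $b(F)\le\bu(F)<n/2$. By Fubini's theorem, $\bu(F)$ is at most the infimum in the statement. By Proposition \ref{propCore} (2), this infimum is at most $b(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmFinite}]
Choose $d\geq 1$ such that $V_d$ spans $\bR\{x\}/(\pa_1f,\ldots,\pa_nf)$. Then $f+P$ is a versal deformation, see \cite[Vol.~I, \S8]{AGV}. That is, every deformation of $f$ is obtained from it by an analytic substitution $P=P(y)$ and a change of the coordinates $x$ depending analytically on $y$. So (\ref{eqReg}) holds with $b=b_d$ in every deformation, for amplitudes supported near $0$.

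By Fubini's theorem, $\beta(G)\ge b_d$ for all extensions $G$. Hence $\bu(f)\ge b_d$ by Theorem \ref{thmMain}. The reverse inequality follows from Proposition \ref{propCore} (2) and Lemma \ref{lemFubini} if $b_d<n/2$, and from $\bu(f)\le n/2$ otherwise. Thus $\bu(f)=b_d$, which proves (1).

Suppose that $b_d<n/2$. The complex curve $\{\pa_xG_K=0\}$ is finite over the $t$-axis, because $f$ has finite multiplicity. For all but finitely many $a$, the function $\pa_tG_K+aMt^{M-1}$ does not vanish identically on any branch of this curve. For such $a$ the germ $G_K+at^M$ has finite multiplicity, and (2) follows. For (3), take $K=\lfloor M/A\rfloor$ and use the deformation $G_K(x,\delta t)+t^M$ as before. This gives the last inequality for large $M$. The remaining $M$ are covered by (\ref{eqMorse}), and the first two inequalities are Lemma \ref{lemFubini}.

Suppose that $b_d=n/2$. Then (3) follows from (\ref{eqMorse}) and Lemma \ref{lemFubini}. Also $f$ is non-degenerate, since a degenerate critical point is adjacent to one of type $A_2$, which has exponent $n/2-1/6$. So the extensions $f+t^M$, of exponent $n/2+1/M$, prove (2).
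\end{proof}

\section{Examples}\label{secExa}

\begin{example}
Let $f=|x|^{2k}$ with $n\ge2$ and $k\ge2$, so that $\beta(f)=n/(2k)$. The extension $(|x|^2-t)^k$ has exponent $1/k$. For any extension $G$, the number $\beta(G)\ge\rlct(G)$ is at least the complex log canonical threshold of $G$. This threshold does not increase under restriction to a hyperplane \cite{DK}, and for $f$ it equals $1/k$. So Theorem \ref{thmMain} gives $\bu(f)=1/k$.
\end{example}

\begin{example}\label{exaRays}
As in Varchenko's example \cite{Va}, we use a perturbation that creates a small real sphere. Let $k\ge12$ and $e>2k$. Let $P$ be a generic homogeneous polynomial of degree $e$ on $\bR^k$. On $\bR^k\times\bR$ consider
$$f(x,v)=v^2-2v|x|^2+P(x),$$
which has an isolated critical point at the origin. Let $F$ be the family of its linear perturbations:
$$
F=f+\xi\cdot x+2\eta v=(v-|x|^2+\eta)^2+g_{\xi,\eta}(x),\qquad g_{\xi,\eta}=-(|x|^2-\eta)^2+P(x)+\xi\cdot x .
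$$
The first square adds $1/2$ to all exponents.

{\it Every member of the family has individual exponent at least $1/2+k/4$ at every point.} The real symmetric matrices with an eigenvalue of multiplicity at least $j$ form a set of codimension $j(j+1)/2-1$. For $p\neq0$, the map $P\mapsto\Hess P(p)$ is onto the symmetric matrices. By a dimension count on the unit sphere, for generic $P$ all eigenvalues of $\Hess P(p)$ have multiplicity at most $\sqrt{2k}$, for every $p\ne0$. Now $\Hess g_{\xi,\eta}(p)-\Hess P(p)$ is a scalar matrix plus a matrix of rank one. So $\Hess g_{\xi,\eta}(p)$ has rank at least $k-\sqrt{2k}-1\ge k/2$, and $\beta(g_{\xi,\eta},p)\ge k/4$. The point $p=0$ is non-critical if $\xi\ne0$, and non-degenerate if $\xi=0$ and $\eta\ne0$. Finally, $\beta(g_{0,0})\ge\rlct(g_{0,0})=k/4$.

{\it However, $\bu(F)\le1+(k-2)/e<3/2$.} Suppose that the phases $g_{0,\eta}$ satisfy a uniform estimate with an exponent $\gamma<1$. By Fourier inversion, the sets $\{|g_{0,\eta}|\le\epsilon\}$ then have volume $O(\epsilon^\gamma)$ near the origin, uniformly in $\eta$. Take $\eta=s^2$ with $s\to0$. The shell $\{\,\big||x|^2-s^2\big|\le s^{e/2}\}$ has volume at least $cs^{k-2+e/2}$, and $|g_{0,\eta}|\le Cs^e$ on it. Hence $\gamma\le1/2+(k-2)/e$.

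Thus the Fourier transform of a smooth measure on the graph of $f$ decays much faster along each fixed ray than it does uniformly in the direction. By Theorem \ref{thmFamily}, the uniform rate is nevertheless an infimum of individual exponents, in one more variable.
\end{example}

\end{document}
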